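\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\tilde O}
\newcommand{\algbox}[1]{\begin{center}\fbox{\begin{minipage}{0.93\textwidth}#1\end{minipage}}\end{center}}

\title{Subquadratic Information Dissemination in Dynamic Networks\\ with Small Messages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that \emph{network coding} gives a polynomial speedup in the dynamic network model of Kuhn, Lynch and Oshman [STOC '10] even when messages have only $O(\log n)$ bits. The model lets an adaptive adversary rewire the network in each round, as long as it stays connected.

Flooding spreads $n$ tokens of $O(\log n)$ bits to $n$ nodes in $O(n^2)$ rounds. Haeupler and Karger [PODC '11] reduced this to $O(n^2/\log n)$, which has remained the best bound. Their speedup is limited by the number of coding coefficients that fit into a message.

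We give a Las Vegas algorithm for the same model and message size that takes $O(n^{1.781})$ rounds. More generally, it spreads $k$ tokens of $d$ bits with $O(b)$-bit messages in $\tO(n\lceil kd/b\rceil^{0.781})$ rounds. Its packets carry no coefficient vectors. It codes between a small number of publicly described classes of nodes, and it uses sketches to make fast progress whenever the nodes are too diverse to be grouped in this way.
\end{abstract}

\section{Introduction}

This paper breaks the quadratic barrier for all-to-all communication in dynamic networks with logarithmic-size messages.

Our setting is the \emph{dynamic network} model of Kuhn, Lynch and Oshman~\cite{KLO}. An adversary picks a connected graph for each round. Every node sends one message to all its neighbors in that graph, without knowing who they are. The basic task is \emph{$k$-token dissemination}, in which $k$ pieces of information start at arbitrary nodes and must reach everybody. With $k=n$ this suffices to count the nodes or to compute any function of their inputs.

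A single token can be flooded in $n$ rounds, so $nk$ rounds always suffice. Haeupler and Karger~\cite{HK} showed that \emph{random linear network coding} does better. A coded packet must say which linear combination it contains, and a $b$-bit message has room for about $b$ coefficients. Their algorithms accordingly save a factor of about $b$. For $b=\Theta(\log n)$ this is only a logarithm, and later work observed that coding did not seem to offer more for small messages~\cite[footnote 4]{HKuhn}.

We show that it offers a polynomial factor. The idea is to distinguish two situations. If the nodes fall into a few classes with the same knowledge, we can afford to tell everybody what each class knows. Network coding can then be run between the classes, with coefficients that all nodes compute for themselves. If there are many different states of knowledge, then any connected graph has many edges whose endpoints differ, and short sketches let many of these edges carry useful information at once.

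Balancing the two situations gives $\tO(nk^{4/5})$ rounds. Describing the classes is itself a smaller dissemination problem, and solving it recursively lowers the exponent of $k$ to $0.781$.

\section{Our Results}\label{sec:results}

We now state the bounds. The model is that of~\cite{HK} and is defined in Section~\ref{sec:model}. The notation $\tO$ hides factors polylogarithmic in $n$.

\subsection{The Role of Message Size}

There are $k\le n$ tokens of $d$ bits, and messages have $O(b)$ bits, where $b\ge\max\{d,\log n\}$. We measure the input by the number of messages it fills,
\[
\kappa=\lceil kd/b\rceil .
\]
If a message is as large as a token then $\kappa=k$.

\subsection{Earlier Algorithms}

Flooding takes $O(n\kappa)$ rounds, and this is optimal for knowledge-based token forwarding (\cite{KLO}, see \cite[Theorem 2.1]{HK}). The bound we improve is the following.

\begin{theorem}[{\cite[Theorem 2.3]{HK}}]\label{thm:HK}
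With high probability, $k$-token dissemination can be solved in
\[
O\Big(\min\Big\{\frac{nkd}{b^2}+nb,\ \frac{nkd\log n}{b^2}+n\log n\Big\}\Big)
\]
rounds.
\end{theorem}

Up to logarithms this is $n\kappa/b+n$, so for a fixed message size it grows linearly in $\kappa$.

\subsection{Network Coding with Small Messages}

Our main theorem makes the dependence on $\kappa$ polynomially sublinear.

\begin{theorem}\label{thm:main}
For every constant $\beta>(\sqrt{17}-1)/4=0.78077\ldots$ there is a Las Vegas algorithm that solves $k$-token dissemination against an adaptive adversary in
\[
\tO(n\kappa^{\beta})
\]
rounds, in expectation and with high probability. The nodes need not know $k$.
\end{theorem}

Larger messages lower the exponent further.

\begin{theorem}\label{thm:large}
In the same sense, $k$-token dissemination can be solved in $\tO(n\kappa^{3/4}+n\kappa^{4/5}/b^{2/5})$ rounds.
\end{theorem}

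Some special cases show what these bounds mean.
\begin{itemize}
\item For $b=d=\Theta(\log n)$ and $k=n$ the running time drops from $O(n^2/\log n)$ to $O(n^{1.781})$. The same bound holds for counting the nodes exactly and for computing any function of $O(\log n)$-bit inputs.
\item For logarithmic messages, coding is polynomially faster than every knowledge-based token forwarding algorithm. The gap known before was logarithmic.
\item For $b=d\ge k^{1/8}$ the running time is $\tO(nk^{3/4})$.
\item Up to logarithms, we gain a factor $\kappa^{\Omega(\varepsilon)}$ over Theorem~\ref{thm:HK} whenever $b\le\kappa^{1/4-\varepsilon}$. We claim no improvement for $b\ge\kappa^{1/4}$ or for polylogarithmic $\kappa$.
\end{itemize}
The model leaves local computation unrestricted. We use this in Lemma~\ref{lem:streams}, where coding vectors are found by exhaustive search.

\section{Related Work}

The model is due to Kuhn, Lynch and Oshman~\cite{KLO}. Haeupler~\cite{H} proved that network coding takes $O(n+k)$ rounds if coefficients can be sent for free. Haeupler and Karger~\cite{HK} charged for the coefficients and obtained Theorem~\ref{thm:HK}. We use the projection analysis of~\cite{H}, which follows one direction of the coefficient space at a time. From~\cite{HK} we take random forwarding and the plan of reducing dissemination to indexed broadcast.

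Dutta et al.~\cite{DPRSV} proved that token forwarding needs $\Omega(nk/\log n)$ rounds against a \emph{strongly} adaptive adversary, which sees the messages of a round before choosing the graph. Haeupler and Kuhn~\cite{HKuhn} extended this bound in several directions. That adversary is stronger than the one in~\cite{HK} and here. A recent lower bound of Blanc, Di Luna and Viglietta~\cite{BDV} concerns deterministic algorithms with one-bit messages and does not apply to our setting either.

The subquadratic bounds known for small messages all need extra assumptions. These include a random initial token distribution or advance knowledge of all graphs~\cite{DPRSV}, rapidly mixing graphs~\cite{DMP}, and randomly perturbed graphs~\cite{DFGN}. Augustine et al.~\cite{AALPR}, who study token forwarding against an oblivious adversary, ask whether any algorithm achieves $O(n^{2-\varepsilon})$ rounds. They give a \emph{centralized} one with $\tO(n^{3/2})$ rounds. Theorem~\ref{thm:main} gives a distributed subquadratic algorithm, even against an adaptive adversary. Since it codes, it leaves the question for distributed token forwarding open.

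After~\cite{H,HK}, the closest work is the symmetric difference protocol of Dutta et al.~\cite{DPRSV}. The idea that sampling from differences is fast when the nodes' knowledge is diverse is theirs, and they obtain this diversity from a random start. Our sketch is one level of a standard $\ell_0$-sampler (see~\cite{JST}), checked with the characteristic polynomials used in set reconciliation~\cite{MTZ}. Coding the dyadic prefixes of a stream separately follows priority encoding transmission~\cite{PET}. What we add is the coding between classes, and the proof that either it or the sketches must make progress.

\section{Problem Description}\label{sec:model}

\subsection{The Dynamic Network Model}

The node set $V$ is fixed, and nodes have unique identifiers of $O(\log n)$ bits. As in~\cite{HK}, they know the network size up to a factor of two. We write $n$ for the known bound, so $n/2\le|V|\le n$. In each round the \emph{adaptive adversary} sees the entire past, including the states of all nodes, and picks a connected undirected graph on $V$. Each node then flips private coins and chooses an $O(b)$-bit message without seeing this graph. All its neighbors receive the message.

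\paragraph{Remarks.}
\begin{itemize}
\item \emph{With high probability} means with probability $1-n^{-\gamma}$ for any prescribed constant $\gamma$. We let $C\ge120$ be an integer constant that is large enough in terms of $\gamma$ and the identifier length. Logarithms are binary.
\item We assume that $n$ exceeds a suitable constant, since otherwise flooding suffices. By fixing its coins we may assume that the adversary is deterministic.
\item We work over the field $F$ with $q=2^{2Cb}$ elements. An element has $O(b)$ bits, and $\sqrt q\ge n^C$.
\end{itemize}

\subsection{The $k$-Token Dissemination Problem}

The adversary chooses $k\le n$ tokens and gives each to one or more nodes. Every node must output the set of all tokens and terminate. Until Section~\ref{sec:check} we assume that an upper bound $k$ is known, and we allow a small probability of error. All procedures run for a number of rounds fixed in advance, whether or not an error occurs.

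We use three subproblems.
\begin{description}
\item[flooding:] Nodes have $O(b)$-bit values. If each keeps sending the smallest value it has seen, all know the minimum after $n$ rounds. Repeating this finds the $j$ smallest distinct values in $jn$ rounds, without error. It also lets the node with the smallest identifier, the \emph{leader}, publish $O(b)$ random bits in $O(n)$ rounds.
\item[$(c,K)$-indexed-broadcast:] The coordinates of a vector $x\in F^K$ are divided among fewer than $c$ \emph{sources}. Everybody knows which source has which coordinates. All nodes must learn $x$.
\item[$c$-table-broadcast:] A $0/1$ table of known dimensions has fewer than $c$ rows and at most $3c\log n$ columns. Each row is known, with its row number, to at least one node. All nodes must learn the table.
\end{description}
We write $B(c)$ for the running time of an algorithm that solves $c$-table-broadcast with high probability. This algorithm is chosen in Section~\ref{sec:recursion}.

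\section{Network Coding between Classes}\label{sec:algorithm}

This section describes our algorithm for $(c,K)$-indexed-broadcast. Let $c\ge2$ and $K$ be powers of two with
\begin{equation}\label{eq:range}
c^4\le n\qquad\text{and}\qquad c^4\le K\le n^2 .
\end{equation}
Set
\[
r=K/c^2,\qquad m=n/c^2,\qquad M=c(\log r+2),\qquad P=\lceil C\log^3 n\rceil\cdot nr/c .
\]
Then $r\ge c^2$, $m\ge c^2$ and $M\le3c\log n$. The algorithm has $8c^2$ \emph{phases}. Each consists of $2P$ rounds in which packets are exchanged, followed by some bookkeeping.

\subsection{Classes, Streams and Packets}

Each node $v$ has a subspace $Z_v\subseteq F^K$ and knows $w\cdot x$ for all $w\in Z_v$. Initially $Z_v$ is spanned by the unit vectors of the coordinates that $v$ owns.

The nodes are partitioned into at most $c$ nonempty \emph{classes}. Class $i$ has a subspace $W_i$ that is known to all nodes and satisfies $W_i\subseteq Z_v$ for each member $v$. Initially each source $v$ is a class with subspace $Z_v$, and the other nodes form a class with subspace $\{0\}$.

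At the start of a phase each class $i$ is assigned a public \emph{stream} $g_{i,1},\dots,g_{i,r}\in W_i$. The \emph{objects} of the phase are the following lists of vectors. For each class $i$ there is one canonical basis of $W_i$, and there are the \emph{prefixes} $(g_{i,1},\dots,g_{i,\ell})$ for $\ell=1,2,4,\dots,r$. This makes at most $M$ objects. We give them public numbers in $\{1,\dots,M\}$, which we also regard as distinct elements of $F$.

Node $v$ \emph{holds} an object if all its vectors lie in $Z_v$. The \emph{pattern} $S_v$ is the set of objects that $v$ holds. We write $p_v(i)$ for the length of the longest prefix of stream $i$ that $v$ holds, or $0$ if it holds none.

For an object $o=(g_1,\dots,g_\ell)$ and a point $\alpha\in F$, let
\[
e_o(\alpha)=\sum_{j=1}^{\ell}\alpha^{j-1}g_j .
\]
A \emph{packet} of $o$ is a triple $(o,\alpha,e_o(\alpha)\cdot x)$. It has $O(b)$ bits, and every holder of $o$ can compute it. Vandermonde matrices are invertible, so the vectors $e_o(\alpha)$ at any $\ell$ distinct points span the same space as $o$.

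A node makes a \emph{new point} as follows. The first half of its bits is a \emph{label}, consisting of the phase, the round within the phase, the node's identifier, and one bit saying which of the two message parts below it is for. The second half is uniformly random. New points are therefore always distinct. A \emph{new packet} is a packet at a new point.

\subsection{Choosing the Streams}

As in~\cite{H,HK}, we track each direction $\mu\in F^K\setminus\{0\}$ separately.

\begin{definition}
Class $i$ \emph{senses} $\mu$ if $W_i$ is not orthogonal to $\mu$. Let $I$ be the set of classes that sense $\mu$ at the start of a phase. The phase \emph{masks} $\mu$ if there are integers $a_i\ge0$, for $i\in I$, with $\sum_i a_i=r$ such that $g_{i,j}\cdot\mu=0$ for all $i\in I$ and $j\le a_i$.
\end{definition}

If $\mu$ is not masked, then every node with $\sum_{i\in I}p_v(i)\ge r$ holds a prefix that is not orthogonal to~$\mu$.

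\begin{lemma}\label{lem:streams}
There is a deterministic rule, depending only on the public history, that chooses the streams so that each $\mu$ is masked in at most $3c^2$ of the $8c^2$ phases.
\end{lemma}
\begin{proof}
Give $\mu$ the weight $q^{rf(\mu)/2}$, where $f(\mu)$ is the number of phases that have masked it so far. The rule picks the lexicographically first streams that minimize the new total weight.

Suppose instead that the $g_{i,j}\in W_i$ were uniform and independent. There are at most $2^{r+c}\le4^r$ choices of $(a_i)$, and each masks $\mu$ with probability $q^{-r}$. So $\mu$ would be masked with probability at most $(4/q)^r\le q^{-r/2}$, and its expected weight would at most double. Hence the total weight at most doubles under the rule.

The total starts below $q^K$, so in the end $q^{rf(\mu)/2}\le2^{8c^2}q^K$. This gives
\[
f(\mu)\le \frac{2K}{r}+\frac{16c^2}{r\log q}\le3c^2 .\qedhere
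\]
\end{proof}

\subsection{Sketching a Pattern}

A sender does not know which objects its neighbors lack. The following standard sketch lets a neighbor cancel the objects that they share. Let $\sigma=1/(16(\lceil\log n\rceil+3))$.

\begin{lemma}\label{lem:sketch}
Let $S,S'\subseteq F$ have at most $n$ elements each, and let $y:F\to F$. A sender that knows $S$ and $y|_S$ can compute a random $O(b)$-bit \emph{sketch}, from which a receiver that knows $S'$ and $y|_{S'}$ extracts at most one pair. Call a pair \emph{correct} if it is $(o,y(o))$ with $o\in S\setminus S'$.
\begin{enumerate}
\item An incorrect pair is extracted with probability at most $(n+1)/q$.
\item If $S\ne S'$ and $|S|\ge|S'|$, a correct pair is extracted with probability at least $\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sender draws $j\in\{0,\dots,\lceil\log n\rceil+2\}$ and $a,a',z\in F$ uniformly. Let $R$ be the set of $o\in F$ for which $ao+a'$ begins with $j$ zero bits. The sketch consists of $j,a,a',z$ and
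\[
\sum_{o\in S\cap R}o,\qquad \sum_{o\in S\cap R}y(o),\qquad \prod_{o\in S\cap R}(z-o).
\]
The receiver subtracts the corresponding two sums over $S'\cap R$ and obtains a pair $(o^*,y^*)$. It extracts this pair if
\[
\prod_{o\in S\cap R}(z-o)=(z-o^*)\prod_{o\in S'\cap R}(z-o).
\]
Note that $o^*$ does not depend on $z$. If the two sides are equal as polynomials, then $S\cap R$ is the disjoint union of $S'\cap R$ and $\{o^*\}$, and the pair is correct. Otherwise they agree for at most $n+1$ values of $z$. This proves the first claim.

For the second let $\Delta=|S\triangle S'|$, so that $|S\setminus S'|\ge\Delta/2$. Some allowed $j$ satisfies $2\Delta\le2^j<4\Delta$. Condition on this $j$. By pairwise independence, a given $o\in S\setminus S'$ is the only element of $S\triangle S'$ in $R$ with probability at least $2^{-j}(1-\Delta2^{-j})\ge1/(8\Delta)$. These events are disjoint, each yields a correct pair, and together they have probability at least $1/16$.
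\end{proof}

\subsection{The Algorithm}

Each node $v$ keeps a list $L_v(o)$ of packets for every prefix $o$. \emph{Time $t$} means the start of the $t$th exchange round of the current phase, and $S_v(t)$ is the pattern at that time.

\algbox{
Algorithm \texttt{class-code}

\medskip
\textbf{repeat} $8c^2$ times
\begin{enumerate}
\item Choose the streams by Lemma~\ref{lem:streams} and empty all lists.
\item For $2P$ rounds each node $v$ sends a message with two parts.

\emph{relay:} Pick $o\in\{1,\dots,M\}$ uniformly. If $o$ is a prefix that $v$ holds, send a new packet of $o$. If $o$ is a prefix that $v$ does not hold, send a uniform element of $L_v(o)$, if there is one. Otherwise leave this part empty.

\emph{sketch:} Make a new point $\alpha$. Send $\alpha$ and a sketch of $S_v$ with values $y(o)=e_o(\alpha)\cdot x$.
\item The leader draws $\tau\in\{P+1,\dots,2P\}$ and $z\in F$ uniformly and publishes them.
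\item Flood the $c$ smallest distinct \emph{fingerprints} $\prod_{o\in S_v(\tau)}(z-o)$.
\item If there are fewer than $c$ fingerprints, the nodes with the $i$th smallest one form the new class $i$. Publish the patterns $S_v(\tau)$ of the classes by table-broadcast, and let $W_i$ be the span of the objects in the pattern of class $i$. Otherwise keep the old classes and subspaces and wait $B(c)$ rounds.
\end{enumerate}
}

In step 2 a receiver $v$ first decodes all sketches against its pattern from the start of the round. Each extracted pair, together with the sender's $\alpha$, is a packet. It then goes through all packets of the round in any order. It \emph{accepts} a packet unless it has accepted the same packet before or holds its object by now. When it accepts a packet of $o$ at $\alpha$, it extends $Z_v$ by $e_o(\alpha)$. If the packet came from a relay part, it also adds it to $L_v(o)$. Packets extracted from sketches are never forwarded.

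Step 5 preserves $W_i\subseteq Z_v$. Moreover, each node holds the basis of its old class, so the subspace of the class containing a given node never shrinks.

\section{Analyzing the Algorithm}\label{sec:analysis}

Three kinds of error can occur. A sketch can yield an incorrect pair, two different patterns can have the same fingerprint, or a table-broadcast can fail. The first two have probability at most $(n+1)/q$ each time, and there are polynomially many opportunities. So with high probability no error occurs. We analyze the process in which incorrect pairs are discarded and steps 4 and 5 always act on the true patterns. It coincides with the algorithm until the first error.

\begin{definition}
The \emph{backlog} $D(t)$ is the number of distinct packets that, at time $t$, lie in some list $L_v(o)$ whose owner $v$ does not hold $o$. Exchange round $t$ is \emph{busy} if at time $t$ there are at least $c$ distinct patterns or $D(t)\ge cMr$. Otherwise it is \emph{quiet}.
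\end{definition}

We show that busy rounds are rare, because they make nodes accept many packets. We then show that if round $\tau$ is quiet, the streams of every set of classes have reached $m$ further nodes.

\subsection{Busy Rounds}

An accepted packet need not enlarge $Z_v$, and the adversary knows the packets that are waiting in the lists. The next lemma shows that it cannot profit much from this.

\begin{lemma}\label{lem:accepted}
The expected number of acceptances, summed over all nodes and phases, is at most $3nK$.
\end{lemma}
\begin{proof}
There are at most $n^7$ labels and at most $n$ object numbers. Think of the random half of each point as drawn in advance, independently for each label. The packets that one node accepts have distinct labels.

Fix a node $v$ and a sequence of $2K$ pairs, each consisting of a label and an object number, with distinct labels and nondecreasing phases. Let $\alpha_l$ and $o_l$ be the point and the object named by the $l$th pair. An unused number names the empty object. Let $Y_0$ be the initial subspace of $v$, and let $Y_l$ be the span of $Y_{l-1}$ and $e_{o_l}(\alpha_l)$. Call $l$ \emph{wasted} if $o_l$ is not contained in $Y_{l-1}$ and yet $Y_l=Y_{l-1}$.

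Reveal the randomness phase by phase. Within a phase reveal first its points $\alpha_l$, in order, and then everything else. The objects of a phase depend only on earlier phases, so $o_l$ and $Y_{l-1}$ are determined before $\alpha_l$ is revealed. If $o_l$ is not contained in $Y_{l-1}$, choose $\mu$ orthogonal to $Y_{l-1}$ but not to $o_l$. Then $e_{o_l}(\alpha)\cdot\mu$ is a nonzero polynomial in $\alpha$ of degree less than $K$. So $l$ is wasted with conditional probability at most $K/\sqrt q$. The probability that at least $K$ positions are wasted is therefore at most $4^K(K/\sqrt q)^K$.

If a node accepts $2K$ packets, at most $K$ of them raise its dimension. The first $2K$ then form a sequence with at least $K$ wasted positions. By a union bound over nodes and sequences, this has probability at most
\[
n\cdot n^{16K}\cdot4^K(K/\sqrt q)^K\le n\,(4n^{18-C})^K\le n^{-8}.
\]
There are never more than $n^8$ acceptances, so the expectation is at most $2nK+1$.
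\end{proof}

\begin{lemma}\label{lem:busy}
The expected number of phases in which round $\tau$ is busy is at most $c^2$.
\end{lemma}
\begin{proof}
A \emph{completion} occurs when a node comes to hold an object during an exchange round. Let $\Phi$ be the number of acceptances so far plus $c$ times the number of completions. A phase has at most $nM$ completions. By Lemma~\ref{lem:accepted} and~\eqref{eq:range}, the final value satisfies
\begin{equation}\label{eq:phi}
\E\,\Phi\le3nK+8c^3nM=O(nK\log n).
\end{equation}

Condition on the past and on the graph of a busy round. We claim that $\Phi$ grows by at least $\sigma c/4$ in expectation. Call a packet received by $v$ an \emph{offer} if, at the start of the round, $v$ has not accepted it and does not hold its object. Either $v$ accepts all its offers or it has a completion. So a node with $X$ distinct offers adds at least $\min\{X,c\}$ to $\Phi$.

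If $X$ is a sum of independent $0/1$ variables and has mean $\lambda$, then
\begin{equation}\label{eq:trunc}
\E\min\{X,c\}\ge\tfrac12\min\{\lambda,c\}.
\end{equation}
Indeed, by lowering the success probabilities we may assume $\lambda\le c$. Then use $\min\{X,c\}\ge X-X^2/(4c)$ and $\E X^2\le\lambda^2+\lambda\le2c\lambda$.

It now suffices to bound the number of distinct offers to each $v$ from below by such a sum, with means $\lambda_v$ that satisfy $\sum_v\lambda_v\ge\sigma c/2$. The claim then follows from~\eqref{eq:trunc}, because $\sum_v\min\{\lambda_v,c\}\ge\min\{\sum_v\lambda_v,c\}$.

\emph{Case 1: there are at least $c$ patterns.} By connectivity, at least $c-1\ge c/2$ edges join nodes with different patterns. Direct each from $u$ to $v$ so that $|S_u|\ge|S_v|$. By Lemma~\ref{lem:sketch}, the sketch of $u$ gives $v$ an offer with probability at least $\sigma$. Different senders use independent coins and different labels. Hence $\sum_v\lambda_v\ge\sigma c/2$.

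\emph{Case 2: the backlog is at least $cMr$.} Fix a prefix $o$ and a connected component $N$ of the subgraph induced by the nodes that do not hold $o$. Each list $L_v(o)$ with $v\in N$ has fewer than $r$ packets. We designate the following events.
\begin{itemize}
\item Some node holds $o$, so some $v\in N$ has a neighbor $u$ that holds $o$. Choose one such edge, and designate the event that $u$ relays a new packet of $o$ to $v$. It has probability $1/M$.
\item For each packet that is in some but not all of the lists $L_v(o)$ with $v\in N$, choose one edge of $N$ from a node $u$ that has it to a node $v$ that lacks it. Designate the event that $u$ relays this packet to $v$. It has probability at least $1/(Mr)$.
\end{itemize}
Fewer than $r$ packets are in all these lists. So the designated probabilities add up to at least $1/(Mr)$ times the number of distinct packets of $o$ listed in $N$. Summed over all $o$ and $N$, they are at least $cMr/(Mr)=c$.

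For a fixed receiver, the designated events give distinct offers. Those with the same sender are mutually exclusive, and different senders are independent. Grouping them by sender gives the required sums, with $\sum_v\lambda_v\ge c$.

This proves the claim. By~\eqref{eq:phi}, the expected number of busy rounds is $O(nK\log^2n/c)$, with an absolute constant. In each phase $\tau$ is drawn after the exchange rounds and is uniform among $P$ of them. Dividing by $P\ge CnK\log^3n/c^3$ gives $O(c^2/(C\log n))\le c^2$.
\end{proof}

\subsection{Quiet Rounds}

The adversary could deliver many packets and scatter them so thinly that no receiver can decode. Scattered packets stay in the backlog, however, so a small backlog rules this out.

\begin{lemma}\label{lem:quiet}
With probability at least $1-e^{-n}$ the following holds for every phase and every nonempty set $I$ of classes at its start. Let $U$ be the union of these classes, and let $A(t)$ be the set of nodes with $\sum_{i\in I}p_v(i)\ge r$ at time $t$. If round $\tau$ is quiet, then
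\[
|A(\tau)|\ge\min\{|V|,\,|U|+m\}.
\]
\end{lemma}
\begin{proof}
Fix the phase, the history before it, and $I$. The sets $A(t)$ contain $U$ and only grow. In each round $t\le P$ with $A(t)\ne V$, choose an edge from some $u_t\in A(t)$ to some $v_t\notin A(t)$. This choice, like the choice of $i$ in the next paragraph, is made by a fixed rule before the coins of the round are flipped. We measure what crosses the edge in two ways.

\emph{Progress towards joining $A$.} Choose $i\in I$ with $p_{u_t}(i)>p_{v_t}(i)$. The prefix of stream $i$ of length $\max\{1,2p_{v_t}(i)\}$ is held by $u_t$ and not by $v_t$. Let $X_t=1$ if $u_t$ picks this prefix for its relay part, and $X_t=0$ otherwise. The conditional mean of $X_t$ is $1/M$.

Fix a node $v$, and take its values $p_v(i)$ at the start of the last round with $v_t=v$. The prefixes of stream $i$ that were used for $v$ have length at most $\max\{1,2p_v(i)\}$. A prefix of length $\ell$ accounts for at most $\ell$ rounds with $v_t=v$ and $X_t=1$, since $v$ holds it after receiving $\ell$ new packets. Therefore
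\begin{equation}\label{eq:X}
\sum_{t:\,v_t=v}X_t\le\sum_{i\in I}(4p_v(i)+1)\le4r+c\le5r .
\end{equation}

\emph{Contribution to the backlog.} For the analysis only, give each node $v$ counters $a_v(i)$, for $i\in I$, that start at zero. When $v_t=v$ and $u_t$ relays a new packet of a length-$\ell$ prefix of a stream $i\in I$, replace $a_v(i)$ by $\max\{a_v(i),\ell\}$. The \emph{deficit} of $v$ is $\max\{0,r-\sum_i a_v(i)\}$. When it reaches zero, we say that $v$ \emph{scores} and we reset its counters to zero. Let $\delta$ be the deficit of $v_t$ before round $t$, and let $\delta'$ be its deficit after the update but before any reset. Set $Y_t=(\delta-\delta')/\delta\in[0,1]$.

The numbers $\xi_i=\max\{0,p_{u_t}(i)-a_{v_t}(i)\}$ add up to at least $\delta$. For each $i$ with $\xi_i>0$, node $u_t$ picks its longest prefix of stream $i$ with probability $1/M$, and then $Y_t=\min\{1,\xi_i/\delta\}$. So the conditional mean of $Y_t$ is at least $1/M$.

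We have $Y_t\le\sum_{j=\delta'+1}^{\delta}1/j$. Hence the values $Y_t$ of one node add up to at most $\sum_{j\le r}1/j\le3\log n$ before its first reset, between two resets, and after its last reset.

Suppose that a node $v\notin A(\tau)$ scores. Its counters then sum to at least $r$, so some $a_v(i)$ exceeds the value of $p_v(i)$ at time $\tau$. The packet that set this counter belongs to a prefix that $v$ still does not hold at time $\tau$. It was new, so $v$ accepted it, and it is counted in $D(\tau)$. Different scores give packets made in different rounds. Thus the nodes outside $A(\tau)$ score at most $D(\tau)$ times in total, and
\begin{equation}\label{eq:Y}
\sum_{t:\,v_t\notin A(\tau)}Y_t\le3(D(\tau)+n)\log n .
\end{equation}

\emph{Combining the two.} The set $A(\tau)$ depends on the future, so we take a union bound over its possible values. For a fixed $R\subseteq V$ let $Q_t=X_t$ if $v_t\in R$, and $Q_t=Y_t$ if $v_t\notin R$. If $A(t)=V$ let $Q_t=1$. Each $Q_t$ lies in $[0,1]$ and has conditional mean at least $1/M$. Since $e^{-s}\le1-s/2$ on $[0,1]$, the conditional mean of $e^{-Q_t}$ is at most $e^{-1/(2M)}$. Markov's inequality gives
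\[
\Pr\Big[\sum_{t\le P}Q_t<\frac{P}{2M}-3n\Big]\le e^{-3n}.
\]
There are at most $8c^2\cdot2^c\cdot2^n\le e^{2n}$ choices of the phase, $I$ and $R$. With probability at least $1-e^{-n}$ none of these events occurs.

Assume this, and let round $\tau$ be quiet with $A(\tau)\ne V$. Take $R=A(\tau)$. No $v_t$ lies in $U$, so \eqref{eq:X} and~\eqref{eq:Y} give
\[
5r\,|A(\tau)\setminus U|\ge\frac{P}{2M}-3n-3(cMr+n)\log n .
\]
Our parameters satisfy $P/(2M)\ge(C/6)\,mr\log^2n$, as well as $n\le mr$ and $cM\le3m\log n$. The right side is therefore at least $(C/6-15)\,mr\log^2n\ge5mr$.
\end{proof}

\subsection{Indexed Broadcast}

\begin{lemma}\label{lem:indexed}
Under~\eqref{eq:range}, $(c,K)$-indexed-broadcast can be solved with high probability in
\[
\tO\big(nK/c+c^2B(c)\big)
\]
rounds using $O(b)$-bit messages.
\end{lemma}
\begin{proof}
One run of \texttt{class-code} takes $8c^2(2P+O(cn)+B(c))$ rounds. This is within the bound, since $c^3\le K/c$.

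By Lemma~\ref{lem:busy} and Markov's inequality, with probability at least $3/4$ round $\tau$ is busy in at most $4c^2$ phases. Suppose that this and the conclusion of Lemma~\ref{lem:quiet} both hold.

Fix any $\mu\ne0$, and let $U_\mu$ be the union of the classes that sense it. This set is nonempty at the start, because the initial subspaces span $F^K$, and it never shrinks. By Lemma~\ref{lem:streams}, at least $8c^2-4c^2-3c^2=c^2$ phases have a quiet round $\tau$ and do not mask $\mu$.

Consider such a phase, and let $I$ be the set of classes that sense $\mu$. Every node of $A(\tau)$ holds a prefix that is not orthogonal to $\mu$. There are fewer than $c$ patterns at time $\tau$, so step 5 forms new classes, and the new class of every such node senses $\mu$. By Lemma~\ref{lem:quiet}, the set $U_\mu$ grows by at least $m$ nodes or becomes $V$.

Since $c^2m=n$, in the end every class senses every nonzero $\mu$. Thus $W_i=F^K$ for all $i$, and all nodes know $x$. A run therefore succeeds with probability at least $1/2$, whatever happened before it. We make $O(\log n)$ runs from scratch, and each node takes $x$ from the first run that ends with $Z_v=F^K$. With high probability some run succeeds and no run has an error.
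\end{proof}

\section{From Indexed Broadcast to Token Dissemination}

\subsection{Gathering and Indexing}

Tokens have no indices, and they may start anywhere. We first spread them with the \texttt{random-forward} rule of~\cite{HK} until a few random nodes together know all of them. These nodes become the sources. Their sets may overlap heavily, so they send samples of increasing density, which removes the most duplicated tokens first.

Let $s=\lfloor b/d\rfloor$ and $h=\lceil C(n/c)\log n\rceil$, and let $K$ be the least power of two with $K\ge5C\kappa\log n$.

\algbox{
Algorithm \texttt{sample-broadcast}
\begin{enumerate}
\item For $4\kappa h$ rounds each node sends a uniform $s$-element subset of the tokens it knows, or all of them if it knows fewer.
\item Each node draws a rank of $\lceil C\log n\rceil$ bits. Find the $c-1$ nodes of lowest rank by flooding, breaking ties by identifier. They are the sources, and their token sets are now frozen.
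\item \textbf{for} $j=\log c,\dots,1,0$
\begin{enumerate}
\item Each source selects each of its tokens that has not been broadcast yet, independently with probability $\min\{1,2^{-j}C\log n\}$.
\item The sources flood their identifiers with the numbers of tokens they selected. If these add up to more than $2Ck\log n$, all selections are dropped.
\item Each source packs its selection into field elements, $s$ tokens per element. Order these by source, let the last source pad them with zeros to length $K$, and broadcast them by Lemma~\ref{lem:indexed}.
\end{enumerate}
\end{enumerate}
}

\begin{lemma}\label{lem:reduction}
Let $c$ be a power of two with $2\le c\le\kappa^{1/4}$. With high probability \texttt{sample-broadcast} solves $k$-token dissemination in $\tO(n\kappa/c+c^2B(c))$ rounds.
\end{lemma}
\begin{proof}
We have $k/s\le2\kappa$. As long as a token is not known everywhere, some node that knows it has a neighbor that does not. So in each round of step 1 the token reaches a new node with conditional probability at least $1/(2\kappa)$. By a Chernoff bound it ends up at $\min\{|V|,h\}$ or more nodes, except with probability $e^{-h/4}$.

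With high probability the ranks are distinct, and given this the sources are a uniformly random set. A token known to all nodes is known to a source. A token known to at least $h$ nodes is missed with probability at most $(1-h/n)^{c-1}\le e^{-(C/2)\log n}$. Hence with high probability every token is known to a source.

We claim that before iteration $j$ each token not yet broadcast is in at most $2^j$ of the frozen sets. This holds for $j=\log c$. If it holds for $j$, the expected number of selections is at most $Ck\log n$, so with high probability they are not dropped. A token in more than $2^{j-1}$ sets stays unselected with probability at most $e^{-(C/2)\log n}$. With high probability the claim thus holds for $j-1$, and after iteration $0$ no token remains.

The packed selections fill at most $2Ck\log n/s+c\le K$ field elements. Condition~\eqref{eq:range} holds because $c^4\le\kappa\le n$. Step 1 takes $\tO(n\kappa/c)$ rounds, all flooding takes $\tO(cn)$ rounds, and Lemma~\ref{lem:indexed} is used $\log c+1$ times.
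\end{proof}

\subsection{Checking the Result}\label{sec:check}

The outcome of \texttt{sample-broadcast} can be verified without error. Each node concatenates the vectors it decoded in step 3, using zeros where it could not decode. This gives a list of $K(\log c+1)$ field elements. The nodes agree on how to parse it, because the layout was fixed by flooding.

The nodes now send their lists, one position per round. A node raises an alarm if a neighbor's entry differs from its own, or if one of its initial tokens is missing from its list. A source also raises an alarm if one of its segments differs from what it packed. The alarms are then flooded. All this takes $\tO(n)$ rounds.

If there is no alarm, connectivity implies that all lists are equal. The common list contains every token. It contains nothing else, because the sources obtained their tokens by verbatim forwarding and have checked their segments. Conversely, a successful execution raises no alarm.

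To remove the knowledge of $k$, run the algorithm with the guesses $1,2,4,\dots,n$ and stop at the first one that raises no alarm. If all raise an alarm, flood the tokens one by one. The output is always correct. With high probability the first guess that is at least $k$ succeeds, so the running time grows by at most a logarithmic factor. The worst-case time is polynomial, so the same bound holds in expectation.

\section{Exploiting Recursion and Larger Messages}\label{sec:recursion}

It remains to choose the table-broadcast algorithm and the parameter $c$. Whenever the choices below would give $c<2$, the value of $\kappa$ is bounded by a constant. In that case we flood the tokens, $s$ at a time, and then flood an alarm if any remain. This takes $O(n)$ rounds and has no error.

\subsection{Broadcasting the Table Recursively}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call $\beta\in[1/2,1]$ \emph{achievable} if, for all $k,d,b$ with $k$ a known upper bound, dissemination can be solved with high probability in a fixed number $\tO(n\kappa^\beta)$ of rounds. Flooding shows that $1$ is achievable.

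Suppose that $\beta$ is achievable. A table is determined by the positions of its ones. These are at most $3c^2\log n\le n$ tokens, and each fits into $\lceil\log n\rceil\le b$ bits. Hence we may take $B(c)=\tO(nc^{2\beta})$. Let $c$ be the largest power of two with $c\le\kappa^{1/(3+2\beta)}$. Then $c\le\kappa^{1/4}$, and Lemma~\ref{lem:reduction} gives the running time
\[
\tO\big(n\kappa/c+nc^{2+2\beta}\big)=\tO\big(n\kappa^{\varphi(\beta)}\big),
\qquad\text{where }\varphi(\beta)=1-\frac1{3+2\beta}.
\]
So $\varphi(\beta)$ is achievable. Starting from $1$ we obtain the exponents
\[
\frac45,\qquad\frac{18}{23},\qquad\frac{82}{105}<0.781,\qquad\dots
\]
The map $\varphi$ sends $[1/2,1]$ into itself and has derivative between $0$ and $1/8$ there. The sequence therefore converges to its fixed point, which is the root $(\sqrt{17}-1)/4$ of $2\beta^2+\beta-2$.

For any larger constant, a constant number of levels suffices. Each level costs a polylogarithmic factor and makes polynomially many calls to the next, whose failure probability we choose small enough for a union bound. Section~\ref{sec:check} turns the top level into a Las Vegas algorithm that does not need to know $k$.
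\end{proof}

\subsection{Broadcasting the Table with Larger Messages}

Here we use the indexed-broadcast bound of~\cite[Lemma 5.3]{HK}, which goes back to~\cite{H}. It states that $j$ tokens of $d$ bits with distinct indices $1,\dots,j$ can be delivered to all nodes in $O(n+j)$ rounds, with probability at least $1-2^{-n}$, using messages of $j+d$ bits.

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Cut each row of the table into pieces of $b$ bits. This gives $O(c^2\log n/b+c)$ pieces, and never more than $n$. They are indexed by their positions in the table. Broadcasting them $b$ at a time shows that $B(c)=\tO(nc^2/b^2+nc)$. Lemma~\ref{lem:reduction} then gives
\[
\tO\big(n\kappa/c+nc^4/b^2+nc^3\big)
\]
rounds. Let $c$ be the largest power of two that is at most $\min\{\kappa^{1/4},(\kappa b^2)^{1/5}\}$. The first term dominates, and it is $\tO(n\kappa^{3/4}+n\kappa^{4/5}/b^{2/5})$. Section~\ref{sec:check} applies as before.
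\end{proof}

\section{Conclusion}

The speedup that network coding offers in dynamic networks is not limited by the number of coefficients that fit into a message. With $O(\log n)$-bit messages, all-to-all dissemination and exact counting take $O(n^{1.781})$ rounds against an adaptive adversary.

We have no reason to think that this exponent is optimal, and the gap to the trivial $\Omega(n)$ lower bound remains wide. Within our approach the bottleneck is the table of patterns. If it could be replaced by a summary that is published in $\tO(nc)$ rounds, Lemma~\ref{lem:reduction} would give $\tO(n\kappa^{3/4})$ for every message size. It would also be useful to choose the streams in polynomial time.

Finally, our analysis needs the adversary to fix the graph before the coins of a round are flipped. We do not know whether small messages allow $O(n^{2-\varepsilon})$ rounds deterministically, or against a strongly adaptive adversary.

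\begin{thebibliography}{99}

\bibitem{PET}
A.~Albanese, J.~Bl\"omer, J.~Edmonds, M.~Luby, and M.~Sudan.
Priority encoding transmission.
\emph{IEEE Transactions on Information Theory}, 42(6), 1996.

\bibitem{AALPR}
J.~Augustine, C.~Avin, M.~Liaee, G.~Pandurangan, and R.~Rajaraman.
Information spreading in dynamic networks under oblivious adversaries.
In \emph{DISC}, 2016. arXiv:1607.05645.

\bibitem{BDV}
T.~Blanc, G.~A. Di~Luna, and G.~Viglietta.
Computing in anonymous dynamic networks with one-bit communications.
arXiv:2607.08358, 2026.

\bibitem{DMP}
A.~Das~Sarma, A.~R. Molla, and G.~Pandurangan.
Fast distributed computation in dynamic networks via random walks.
In \emph{DISC}, 2012. arXiv:1205.5525.

\bibitem{DFGN}
M.~Dinitz, J.~Fineman, S.~Gilbert, and C.~Newport.
Smoothed analysis of information spreading in dynamic networks.
\emph{Journal of the ACM}, 71(3), 2024.

\bibitem{DPRSV}
C.~Dutta, G.~Pandurangan, R.~Rajaraman, Z.~Sun, and E.~Viola.
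On the complexity of information spreading in dynamic networks.
In \emph{SODA}, 2013. See also arXiv:1409.7771.

\bibitem{H}
B.~Haeupler.
Analyzing network coding gossip made easy.
In \emph{STOC}, 2011. arXiv:1010.0558.

\bibitem{HK}
B.~Haeupler and D.~R. Karger.
Faster information dissemination in dynamic networks via network coding.
In \emph{PODC}, 2011. arXiv:1104.2527.

\bibitem{HKuhn}
B.~Haeupler and F.~Kuhn.
Lower bounds on information dissemination in dynamic networks.
In \emph{DISC}, 2012. arXiv:1208.6051.

\bibitem{JST}
H.~Jowhari, M.~Sa\u{g}lam, and G.~Tardos.
Tight bounds for $L_p$ samplers, finding duplicates in streams, and related problems.
In \emph{PODS}, 2011.

\bibitem{KLO}
F.~Kuhn, N.~Lynch, and R.~Oshman.
Distributed computation in dynamic networks.
In \emph{STOC}, 2010.

\bibitem{MTZ}
Y.~Minsky, A.~Trachtenberg, and R.~Zippel.
Set reconciliation with nearly optimal communication complexity.
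\emph{IEEE Transactions on Information Theory}, 49(9), 2003.

\end{thebibliography}

\end{document}
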